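\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rmP}{\mathrm{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\dl}{\delta}
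\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Av}{Av}

\title[Polymer coalescence in every dimension]{Coalescence and localization of directed polymers\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that directed polymers and last-passage geodesics coalesce in every dimension. The weights are i.i.d.\ with a smooth density, for instance Gaussian. At zero or low temperature, two paths whose free energies differ by a bounded amount meet within a tight time, uniformly in the terminal condition. Nothing is assumed about the limit shape. Hence the semi-infinite geodesics of every nonanticipating Busemann function form a single tree, and the corresponding polymer measures are tail trivial. We also show that, throughout the very strong disorder phase, the endpoint distribution puts asymptotically all of its mass in one bounded region. For our class of weights, this answers a question of Bates and Chatterjee.
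\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Coalescence of optimal paths is one of the basic tools in the study of planar random growth. Licea and Newman \cite{LN96} proved it for directed rays in first-passage percolation. Damron and Hanson \cite{DH14} and Ahlberg and Hoffman \cite{AH16} obtained versions free of curvature assumptions, and Dembin, Elboim, and Peled \cite{DEP24} gave quantitative bounds. For directed models, coalescence of the paths generated by Busemann functions was established by Georgiou, Rassoul-Agha, and Sepp\"al\"ainen \cite{GRS17} at zero temperature and by Janjigian and Rassoul-Agha \cite{JR20} at positive temperature. The related problem of bigeodesics is treated in the recent preprint \cite{OAI26}. All of these arguments use the fact that planar paths cannot cross without meeting.

Much less is known in higher dimensions. Generalized Busemann functions exist \cite{GJR23}, but, as far as we know, the available results on coalescence rest on unproved hypotheses about fluctuations and curvature; see Alexander \cite{Ale23}. The difficulty is not only technical. On a tree, the low-temperature polymer of Derrida and Spohn \cite{DS88} splits its mass among infinitely many distant valleys, and one has to show that this never happens on a lattice, however large its dimension. The same issue appears in the theory of localization. Carmona and Hu \cite{CH02} and Comets, Shiga, and Yoshida \cite{CSY03} showed that the endpoint distribution has macroscopic atoms in very strong disorder. Bates and Chatterjee \cite{BC20} proved that almost all of the mass lies in one bounded region at a positive density of times. They asked whether there is a single favorite region at almost all times, as there is for the log-gamma polymer \cite{CN16}.

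Our starting point is the identity of Rassoul-Agha, Shen, Zhang, and Zheng \cite{RSZZ26}, which expresses the meeting probability of two O'Connell--Yor polymers through Gaussian integration by parts. It builds on the work of Gu and Quastel \cite{GQ24}; see also \cite{GQX26}. There the noise is differentiated along a spatial translation, and planarity identifies the result. We differentiate instead along a tube around a sampled path. For standard Gaussian weights, two replicas $\ga,\ga'$, and any finite set $D(\ga)$ containing $\ga_t$, integration by parts gives
\begin{equation}\label{guide}
 \EE\sum_{z\in D(\ga)}\om(t,z)=\be\,\PP\bigl(\ga'_t\notin D(\ga)\bigr).
\end{equation}
Thus replicas separate exactly to the extent that the environment around a path is biased upward. We prove, in every dimension, that the total bias in a wide tube is small, and we deduce both coalescence and localization in a single region.

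\subsection{Polymers and geodesics with arbitrary terminal data}

Fix $d\ge1$ and a finite set of steps $\cR\subset\Z^d$ with $\nu=|\cR|\ge2$. The choice $\cR=\{\pm e_1,\dots,\pm e_d\}$ is the usual polymer, and $\cR=\{0,e_1,\dots,e_d\}$ is the corner growth model on $\Z^{d+1}$. The weights $\om(t,z)$, $t\ge0$, $z\in\Z^d$, are i.i.d.\ with density $e^{-U}$, where $U\in C^2(\R)$. We assume throughout that, for some $\kappa<\infty$,
\begin{equation}\label{weights}
 |U''|\le\kappa
 \qquad\text{and}\qquad
 \log\EE e^{\Phi-\EE\Phi}\le\tfrac{\kappa}{2}\|\Phi\|_{\rm Lip}^2
\end{equation}
for every function $\Phi$ of finitely many weights that is Lipschitz in the Euclidean norm. The second condition follows from a logarithmic Sobolev inequality. So \eqref{weights} holds for Gaussian weights, and for any bounded variable plus an independent Gaussian of arbitrarily small variance \cite{Zim13}. Put $\lambda(m)=\log\EE e^{m\om(0,0)}$.

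For $\be\in(0,\infty)$ write $\bigoplus_i u_i=\be^{-1}\log\sum_i e^{\be u_i}$, and for $\be=\infty$ write $\bigoplus_iu_i=\max_i u_i$. Given $n$ and a terminal condition $f:\Z^d\to[-\infty,\infty)$, set
\[
 H(\pi)=\sum_{t=0}^n\om(t,\pi_t)+f(\pi_n),
 \qquad
 F_x=\bigoplus_{\pi:\,\pi_0=x}H(\pi),
\]
where $\pi$ ranges over paths with steps in $\cR$. If $F_x>-\infty$, the quenched measure is $Q_x(\pi)=e^{\be(H(\pi)-F_x)}$. At $\be=\infty$ it is the point mass at the almost surely unique geodesic. Let $\rmP_{x,y}=\EE[Q_x\otimes Q_y]$ be the annealed law of two paths $\ga^1,\ga^2$, and let
\[
 \tau=\min\{t\ge0:\ga^1_t=\ga^2_t\},\qquad \min\emptyset=\infty .
\]
Geodesics coincide after time $\tau$. Polymers are quenched Markov chains with common transition probabilities, so they can be coupled to do the same.

\subsection{Main results}

The first theorem holds under the condition
\begin{equation}\label{SD}
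 \be=\infty\qquad\text{or}\qquad \be\lambda'(\be)-\lambda(\be)>\log\nu .
\end{equation}
It is satisfied for all large $\be$. For standard Gaussian weights it reads $\be^2>2\log\nu$.

\begin{theorem}\label{main}
Let $d\ge1$ and assume \eqref{SD}. For every $K<\infty$,
\[
 \lim_{T\to\infty}\ \sup_{n\ge T}\ \sup_{f,x,y}\
 \rmP_{x,y}\bigl(\tau>T,\ |F_x-F_y|\le K\bigr)=0,
\]
where the inner supremum is over all $f,x,y$ with $F_x,F_y>-\infty$.
\end{theorem}

Some restriction on $F_x-F_y$ is necessary, because $f$ can force the two paths apart. In the usual settings this difference is tight, and the restriction disappears.

Let $\mathbb L\subset\Z_+\times\Z^d$ be closed under the steps $(1,z)$, $z\in\cR$. A \emph{nonanticipating Busemann function} is a random field $\mathsf B:\mathbb L\to\R$, possibly on a larger probability space, such that
\[
 \mathsf B(t,x)=\om(t,x)+\bigoplus_{z\in\cR}\mathsf B(t+1,x+z),
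\]
and such that, for each $t$, the differences of $\mathsf B(t+1,\cdot)$ are independent of the weights at times $\le t$. Such fields arise, for every slope $h$, as weak limits of free-energy differences with $f(z)=h\cdot z$; see \cite{DH14,GJR23}. A $\mathsf B$-path steps from $(t,x)$ to $(t+1,x+z)$ with probability proportional to $e^{\be\mathsf B(t+1,x+z)}$. At $\be=\infty$ it takes the maximizing step.

\begin{corollary}[\textsf{Semi-infinite paths}]\label{cor_semi}
Assume \eqref{SD} and let $\mathsf B$ be a nonanticipating Busemann function. Almost surely, independent $\mathsf B$-paths from any two points of $\mathbb L$ meet. Thus the $\mathsf B$-geodesics form a single tree when $\be=\infty$, and the quenched laws of the $\mathsf B$-paths are tail trivial when $\be<\infty$.
\end{corollary}

\begin{corollary}[\textsf{Point-to-point paths}]\label{cor_p2p}
Assume \eqref{SD} and consider the corner growth model on $\Z^{d+1}$. Fix $x,y\in\Z^{d+1}$ with coordinate sum zero, and choose $w$ uniformly from $\{N,\dots,2N\}^{d+1}$. The meeting time of the paths from $x$ and $y$ to $w$ is tight as $N\to\infty$.
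\end{corollary}

For a free endpoint we reach the entire localized phase. Let $f=0$, write $F^{(n)}$, $Q^{(n)}$, $\rmP^{(n)}$ to display the length, and let $p=\lim_n\EE F^{(n)}_0/n$.

\begin{theorem}\label{main_loc}
Let $d\ge1$, $\cR=-\cR$, and $\be<\infty$. Assume very strong disorder, that is, $\be p<\lambda(\be)+\log\nu$.
\begin{enumerate}
\item[(i)] Almost surely,
\[
 \lim_{R\to\infty}\liminf_{N\to\infty}\frac1N\sum_{n\le N}\max_{z}Q_0^{(n)}\{\|\ga_n-z\|\le R\}=1 .
\]
\item[(ii)] Two replicas stay close at every time:
\[
 \lim_{R\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n\le N}\max_{k\le n}\rmP^{(n)}_{0,0}\bigl(\|\ga^1_k-\ga^2_k\|>R\bigr)=0 .
\]
\item[(iii)] If $x-y$ lies in the group generated by $\cR-\cR$, then
\[
 \lim_{T\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n\le N}\rmP^{(n)}_{x,y}(\tau>T)=0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) is geometric localization with full density in the sense of \cite{BC20}. Its hypothesis is sharp, since otherwise the largest atom vanishes in Ces\`aro mean \cite{CH02,CSY03}. For simple random walk the hypothesis holds at every $\be>0$ when $d\le2$ \cite{CV06,Lac10}. For its equivalence with strong disorder when $d\ge3$, see Junk and Lacoin \cite{JL24}.
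\end{remark}

\begin{remark}[Scope]
We obtain no useful rate of convergence. The proof needs a smooth density, so it does not cover discrete weights, and we do not treat undirected first-passage percolation.
\end{remark}

\subsection{Proof strategy}

There are four steps.

\smallskip\noindent
(1) \emph{Upward deviations are cheap.}
In a slab of suitable length, raising the free energy by $s$ costs only $e^{-o(s)}$. This is the step that fails on a tree. If the cost were exponential, then a few rare segments, placed at arbitrary times, would make a fractional moment too large. Fractional moments are used as in \cite{CV06}, and the detection of rare segments is inspired by \cite{JL24}.

\smallskip\noindent
(2) \emph{There are few near-optimal sites.}
At a typical time, at most $e^{o(s)}$ sites lie within $s$ of the optimum. Otherwise one of them would receive a cheap deviation in the next slab and overtake the rest. For the free endpoint we test this by inserting a slab, in the manner of the cavity method \cite{ASS03}.

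\smallskip\noindent
(3) \emph{The tube is unbiased.}
Suppose that the tube around the optimal path has bias $c>0$. Lowering the tube by a total amount $s$ multiplies the probability by $e^{cs}$ and leaves the path near-optimal. This produces $e^{cs}$ near-optimal sites, contrary to (2). A finite-shift form of \eqref{guide} then keeps the second path in the tube. The link between ties and exponential growth is that of Ruzmaikina and Aizenman \cite{RA05}, and shifts with small $\ell^2$ norm are also central to \cite{DEP24}.

\smallskip\noindent
(4) \emph{Nearby paths meet.}
A local modification, in the tradition of \cite{LN96}, shows that two paths cannot follow each other for long without meeting.

\medskip\noindent\textbf{Frequently used notation and conventions.}
We write $\|\cdot\|$ for the sup norm on $\Z^d$, $\varrho=\max_{z\in\cR}\|z\|$, and $r\cR$ for the $r$-fold sumset. The indicator of the space-time sites of a path is $\ind_\pi$, and $\langle\cdot,\cdot\rangle$ is the $\ell^2$ inner product. The symbols $\PP$ and $\EE$ include all auxiliary randomness. For $\bn\in\Z_+^{\cR}$ let $|\bn|=\sum_zn_z$ and
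\[
 X(\bn)=\bigoplus_\pi\sum_{t=1}^{|\bn|}\om(t,\pi_t),\qquad e(\bn)=\EE X(\bn),
\]
where $\pi$ starts at $0$ and uses each step $z$ exactly $n_z$ times. This function of the weights is $\sqrt{|\bn|}$-Lipschitz, so
\begin{equation}\label{conc}
 \log\EE e^{m(X(\bn)-e(\bn))}\le\kappa m^2|\bn|/2,\qquad m\in\R .
\end{equation}

Theorem~\ref{main} and its corollaries are proved in Sections~\ref{sec_shift}--\ref{sec_done}, and Theorem~\ref{main_loc} in Section~\ref{sec_free}. Step (1) occupies the two appendices.

\section{Proofs of the main results}

\subsection{Two replicas and the shift identity}\label{sec_shift}

We treat all temperatures at once by representing a sample as a maximizer. Let $\Gamma$ be the disjoint union of two finite sets $\Gamma^1,\Gamma^2$ of paths of length $n$. Give $\pi\in\Gamma$ the energy
\[
 \cE(\pi)=\langle\om,\ind_\pi\rangle+\zeta(\pi),
\]
where $\zeta$ is real-valued and independent of $\om$. We assume that $\cE(\pi)-\cE(\pi')$ has no atoms for distinct $\pi,\pi'\in\Gamma$. Let $\ga^i$ be the maximizer in $\Gamma^i$, and let $\cE^i$ be its energy.

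To realize $\rmP_{x,y}$, let $\Gamma^1$ and $\Gamma^2$ consist of the paths from $x$ and from $y$ with $f(\pi_n)>-\infty$. If $\be=\infty$ and $x\ne y$, take $\zeta(\pi)=f(\pi_n)$. If $\be<\infty$, add to this $\be^{-1}$ times i.i.d.\ standard Gumbel variables indexed by $\Gamma$. By the Gumbel-max property, $(\ga^1,\ga^2)$ has quenched law $Q_x\otimes Q_y$, and
\begin{equation}\label{gumbel}
 \cE^1-\cE^2=F_x-F_y+\be^{-1}(\xi_1-\xi_2)
\end{equation}
with standard Gumbel variables $\xi_1,\xi_2$.

Let $\ga$ be the maximizer in all of $\Gamma$. Given $\zeta$, let $\Omega_\pi$ be the set of environments in which $\pi$ is the strict maximizer. For a finitely supported field $v$, let $\cL(\om,v)$ be the logarithm of the ratio of the densities at $\om+v$ and at $\om$. By \eqref{weights},
\begin{equation}\label{lik}
 \cL(\om,v)\ge-\langle U'(\om),v\rangle-\tfrac\kappa2\|v\|_2^2 .
\end{equation}

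\begin{lemma}[\textsf{Shift identity}]\label{shift}
Let $(v_\pi)_{\pi\in\Gamma}$ be deterministic finitely supported fields with $\langle v_\pi,\ind_{\pi'}\rangle\le\langle v_\pi,\ind_\pi\rangle$ for all $\pi,\pi'\in\Gamma$. For every $\Gamma'\subset\Gamma$,
\begin{equation}\label{shift1}
 \PP(\ga\in\Gamma',\ \om-v_\ga\in\Omega_\ga)=\EE\bigl[e^{\cL(\om,v_\ga)};\ \ga\in\Gamma'\bigr].
\end{equation}
Consequently,
\begin{equation}\label{shift2}
 0\le\PP(\om-v_\ga\notin\Omega_\ga)\le\EE\langle U'(\om),v_\ga\rangle+\tfrac\kappa2\EE\|v_\ga\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
The hypothesis gives $\Omega_\pi+v_\pi\subset\Omega_\pi$. Hence the event $\{\ga=\pi,\ \om-v_\pi\in\Omega_\pi\}$ is $\{\om\in\Omega_\pi+v_\pi\}$. Translate by $v_\pi$ and sum over $\pi\in\Gamma'$ to get \eqref{shift1}. For \eqref{shift2}, take $\Gamma'=\Gamma$ and use $1-e^u\le-u$ and \eqref{lik}.
\end{proof}

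We also record a bound valid for all paths $\pi$ from a given point. If $\phi\ge0$ has at most linear growth, then Jensen's inequality and a sum over the paths give
\begin{equation}\label{greedy}
 \EE\max_\pi\sum_{t<T}\ \sum_{\|z-\pi_t\|\le R}\phi(\om(t,z))\le T\bigl(\log\nu+(2R+1)^d\log\EE e^{\phi(\om(0,0))}\bigr).
\end{equation}

\subsection{The tube estimate}

The \emph{tube of order $r$} around $\pi$ has the sections
\[
 D^r_t(\pi)=\pi_{t-r}+r\cR,\qquad t\ge r,
\]
and we set $D_t^r=\emptyset$ for $t<r$. For $r\le t$ these sets increase with $r$, starting from $D_t^0(\pi)=\{\pi_t\}$.

A \emph{deficit function} is a measurable map $(\om,z)\mapsto\Delta_\om(z)\in[0,\infty]$ such that
\begin{equation}\label{deficit}
 |\Delta_{\om-v}(z)-\Delta_\om(z)|\le\sum_t\max_{z'}v(t,z')\qquad\text{for all }v\ge0,
\end{equation}
with $\infty-\infty=0$. The basic example is the loss of free energy caused by forcing the path through $(k,z)$. Given deficit functions $\Delta^k$ and numbers $\dl,s>0$, we say that $\ga^i$ is \emph{crowded at time $k$} if
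\[
 \Delta^k_\om(\ga^i_k)>s\qquad\text{or}\qquad\#\{z:\Delta^k_\om(z)\le3s\}>e^{\dl s}.
\]
We call $\ga^i$ \emph{$(\dl,s,\eps)$-sparse} on an interval of times $I$ if the deficit functions can be chosen so that the probability of crowding, averaged over $k\in I$, is at most $\eps$.

\begin{proposition}\label{tube}
Given $\eps\in(0,1)$ and $K,A\ge1$, there are $\dl,s_0>0$ and, for each $s\ge s_0$, integers $r,T_0$ with the following property. Let $I\subset\{0,\dots,n\}$ be an interval of $T\ge T_0$ integers on which $\ga^1$ is $(\dl,s,\eps)$-sparse and
\begin{equation}\label{hypA}
 \frac1T\sum_{t\in I}\EE\,|U'(\om(t,\ga^i_t))|\le A,\qquad i=1,2 .
\end{equation}
Then
\[
 \frac1T\sum_{t\in I}\PP\bigl(|\cE^1-\cE^2|\le K,\ \ga^2_t\notin D^r_t(\ga^1)\bigr)\le8\eps .
\]
The constants do not depend on $n$, $\Gamma$, or $\zeta$.
\end{proposition}

\begin{proof}
Add $K+1$ to $\zeta$ on $\Gamma^1$. This changes neither $\ga^1$ nor $\ga^2$. On the original event $\mathcal C=\{|\cE^1-\cE^2|\le K\}$ we now have $\ga=\ga^1$, and the energy of $\ga^2$ is within $2K+1$ of the maximum. Put
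\[
 u_0=(2K+1)/\eps,\qquad c=\eps/u_0,\qquad\dl=c/2,\qquad B=2A/\eps,
\]
and choose $s_0\ge u_0$ with $e^{1-cs_0/2}\le\eps$. Fix $s\ge s_0$ and an integer
\[
 J\ge2As\,e^{sB+\kappa s^2+1}/\eps .
\]
Choose integers $1=r_1<r_2<\cdots$ with $\kappa s^2|r_j\cR|\le\eps r_{j+1}$, and let $r=r_{J+1}$. Remove $r$ times from each end of $I$ to obtain $I'$, and write $\Av_k=T^{-1}\sum_{k\in I'}$.

\smallskip\noindent
\emph{Step 1: choice of scale.}
For $\ell\le t$ define the mean bias
\[
 \alpha_t^\ell=\EE\sum_{z\in D^\ell_t(\ga)}U'(\om(t,z)).
\]
Apply \eqref{shift2} with $v_\pi=\eta\ind_{\{t\}\times D_t^\ell(\pi)}$ and let $\eta\downarrow0$. This gives $\alpha_t^\ell\ge0$. The choice $v_\pi=-\eta\ind_{\{t\}\times(D_t^{\ell'}(\pi)\setminus D_t^\ell(\pi))}$ gives $\alpha_t^{\ell'}\le\alpha_t^\ell$ for $\ell\le\ell'\le t$. By \eqref{hypA}, $\sum_{t\in I}\alpha_t^0\le2AT$. Telescoping, we find $j\le J$ with
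\begin{equation}\label{pigeon}
 \frac1T\sum_{t\in I,\ t\ge r}\bigl(\alpha_t^{r_j}-\alpha_t^{r_{j+1}}\bigr)\le\frac{2A}J .
\end{equation}
Let $L=r_{j+1}$. For $k\in I'$ define
\[
 \chi_\pi=\frac1L\sum_{t=k+1}^{k+L}\ind_{\{t\}\times D_t^{r_j}(\pi)},\qquad
 \widehat\chi_\pi=\frac1L\sum_{t=k+1}^{k+L}\ind_{\{t\}\times D_t^{L}(\pi)},\qquad
 \Theta=\langle U'(\om),\chi_\ga\rangle .
\]
Then $\kappa s^2\|\chi_\pi\|_2^2\le\eps$ and $0\le\langle\chi_\pi,\ind_{\pi'}\rangle\le\langle\chi_\pi,\ind_\pi\rangle=1$. Moreover,
\begin{equation}\label{cone}
 \langle\widehat\chi_\pi,\ind_{\pi'}\rangle=1\qquad\text{whenever }\pi'_k=\pi_k,
\end{equation}
because in that case $\pi'_t\in\pi_k+(t-k)\cR\subset D^L_t(\pi)$ for $k<t\le k+L$. By \eqref{pigeon}, the numbers $g_k=\EE\langle U'(\om),\chi_\ga-\widehat\chi_\ga\rangle$ satisfy $\Av_kg_k\le2A/J$.

\smallskip\noindent
\emph{Step 2: lowering the tube keeps $\ga$ optimal through its own site.}
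Let $u_*>0$ be the supremum of those $u$ for which $\ga$ is the strict maximizer, in the environment $\om-u\chi_\ga$, among the elements of $\Gamma$ passing through $(k,\ga_k)$. This property holds exactly for $u\in[0,u_*)$ when $u\geq 0$. Let
\[
 \mathcal A=\{\Theta\ge0,\ |U'(\om(k,\ga_k))|\le B\}.
\]
We claim that
\begin{equation}\label{internal}
 \PP(u_*\le s,\ \mathcal A)\le s\,e^{sB+\kappa s^2+1}g_k .
\end{equation}
For $\eta>0$ let $E_\eta=\{\om+\eta(\widehat\chi_\ga-\chi_\ga)\notin\Omega_\ga\}$. The field $\eta(\chi_\pi-\widehat\chi_\pi)$ is nonpositive and vanishes on $\pi$. Hence \eqref{shift2} gives
\[
 \PP(E_\eta)\le\eta g_k+O(\eta^2).
\]
For $0\le u\le s$ put
\[
 \om_u=\om-u\chi_\ga+s\ind_{\{(k,\ga_k)\}}.
\]
In passing from $\om$ to $\om_u$, a path that avoids $(k,\ga_k)$ gains nothing relative to $\ga$. Therefore $\om_u\in\Omega_\ga$ if $u<u_*$. If also $u_*\le u+\eta$, then \eqref{cone} shows that $\om_u\in E_\eta$.

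On each $\Omega_\pi$ the map $\om\mapsto\om_u$ is a translation. On $\mathcal A$, by \eqref{lik}, it multiplies the density by at least $e^{-sB-\kappa s^2-1}$. The images of the sets $\Omega_\pi\cap\{u<u_*\}$ are disjoint. Thus
\[
 \PP(u<u_*\le u+\eta,\ \mathcal A)\le e^{sB+\kappa s^2+1}\PP(E_\eta).
\]
Take $\eta=s/N$, sum over $u=0,\eta,\dots,s-\eta$, and let $N\to\infty$. This proves \eqref{internal}. By the choice of $J$, we obtain $\Av_k\PP(u_*\le s,\ \mathcal A)\le\eps$.

\smallskip\noindent
\emph{Step 3: a positive bias is unlikely.}
For an environment $\om'$ let $C(\om')=\{z:\Delta^k_{\om'}(z)\le2s\}$. If $|C(\om')|\le e^{\dl s}$, let $\mathcal S(\om')$ be the set of $\pi\in\Gamma$ such that $\pi_k\in C(\om')$ and $\pi$ is the strict maximizer among the paths through $(k,\pi_k)$. Otherwise let $\mathcal S(\om')=\emptyset$. In either case $|\mathcal S(\om')|\le e^{\dl s}$. Define
\[
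 \mathcal G=\{\ga=\ga^1,\ \Theta\ge c,\ u_*>s,\ \ga^1\text{ is not crowded at time }k\}.
\]
On $\mathcal G$ we have $\ga\in\mathcal S(\om-s\chi_\ga)$, by \eqref{deficit} and the definition of $u_*$. Translating by $-s\chi_\pi$ for each $\pi$ and using \eqref{lik}, we get
\[
 e^{\dl s}\ge\sum_{\pi\in\Gamma}\PP(\pi\in\mathcal S(\om))
 \ge\EE\bigl[e^{\cL(\om,-s\chi_\ga)};\ \mathcal G\bigr]\ge e^{cs-1}\PP(\mathcal G).
\]
So $\PP(\mathcal G)\le\eps$. Markov's inequality gives $\Av_k\PP(|U'(\om(k,\ga_k))|>B)\le\eps$. Together with sparsity and Step 2, this yields
\begin{equation}\label{nobias}
 \Av_k\PP(\ga=\ga^1,\ \Theta\ge c)\le4\eps .
\end{equation}

\smallskip\noindent
\emph{Step 4: conclusion.}
Apply \eqref{shift1} with $v_\pi=u_0\chi_\pi$ and $\Gamma'=\Gamma^1$. On $\{\Theta<c\}$ we have $e^{\cL(\om,u_0\chi_\ga)}\ge1-2\eps$. By \eqref{nobias},
\[
 \Av_k\PP(\ga=\ga^1,\ \om-u_0\chi_\ga\notin\Omega_\ga)\le6\eps .
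\]
If $\mathcal C$ occurs and $\om-u_0\chi_\ga\in\Omega_\ga$, then
\[
 u_0\bigl(1-\langle\chi_\ga,\ind_{\ga^2}\rangle\bigr)\le2K+1.
\]
That is, $\ga^2_t\notin D^{r_j}_t(\ga^1)$ for at most a fraction $\eps$ of the times $t\in(k,k+L]$. Now $D_t^{r_j}\subset D_t^r$, and all but $4r+2$ of the times in $I$ belong to exactly $L$ of these windows. The required average is therefore at most $7\eps+(4r+2)/T$.
\end{proof}

\subsection{From tubes to meetings}

We return to $\rmP_{x,y}$. Fix $r\ge1$ and $B>0$. Call a time $t\le n-r$ \emph{linked} if
\[
 \ga^2_{t+r}\in\ga^1_t+r\cR\qquad\text{and}\qquad\ga^1_{t+r}\in\ga^2_t+r\cR .
\]
Call it \emph{tame} if the sum of $|\om(t',z)|$ over $t\le t'\le t+r$ and $\|z-\ga^1_t\|\le3\varrho r$ is at most $B$.

\begin{lemma}[\textsf{Local modification}]\label{meet}
There is $C$, independent of $t,n,f,x,y$, such that
\[
 \rmP_{x,y}(\tau>t,\ t\text{ is linked and tame})\le C\,\rmP_{x,y}(t<\tau\le t+r).
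\]
\end{lemma}

\begin{proof}
Write $u=\ga^1_t$, $u'=\ga^2_t$, $w=\ga^1_{t+r}$, and $w'=\ga^2_{t+r}$. Let $S(z,z')$ be the free energy from $(t,z)$ to $(t+r,z')$, with both end weights included. Let $\Phi(z')$ be the free energy collected after leaving $(t+r,z')$, including $f$. Put $W(z)=\bigoplus_{z'}(S(z,z')+\Phi(z'))$. If $t$ is linked and tame, the four values of $S$ on $\{u,u'\}\times\{w,w'\}$ are bounded in absolute value by $B'=B+r\be^{-1}\log\nu$.

Let $\be<\infty$, and condition on $\om$ and on the paths up to time $t$. The $r$-step transition probabilities are $P(z,z')=e^{\be(S(z,z')+\Phi(z')-W(z))}$. For a linked pair $(w,w')$ with $\Phi(w)\ge\Phi(w')$,
\[
 P(u,w)P(u',w')\le e^{2\be B'}P(u,w)P(u',w).
\]
The opposite case is symmetric. There are at most $|r\cR|^2$ pairs, and $P(u,w)P(u',w)$ is at most the conditional probability of being together at time $t+r$. The claim follows.

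Let $\be=\infty$, and put $G=W(u')-S(u',w)-\Phi(w)\ge0$. Optimality of $w$ for $u$ gives $\Phi(w')\le\Phi(w)+2B$, so $G\le4B$. Add $G$ to the weight at $(t,u')$ and $4B+1$ to the weight at $(t+r,w)$. Every $W(z)$ increases by at most $4B+1$. For $z=u$ and $z=u'$ it increases by exactly this amount, and the new value is attained only through $(t+r,w)$. The new geodesics therefore agree with the old ones up to time $t$, and both visit $(t+r,w)$.

For fixed $(u',w)$, the number $G$ depends only on the weights after time $t$. So the modification is a bijection preserving Lebesgue measure. On the event in question it changes the density by a bounded factor. The images for different $(u',w)$ are disjoint, since this pair can be read off from the new geodesics. This proves the claim.
\end{proof}

\begin{proposition}\label{sparse_meet}
Given $\eps\in(0,1)$ and $K$, there are $\dl,s_0>0$ and, for each $s\ge s_0$, an integer $T_1$ with the following property. If $n\ge T\ge T_1$ and both paths are $(\dl,s,\eps)$-sparse on $\{0,\dots,T-1\}$, then
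\[
 \rmP_{x,y}(\tau>T,\ |F_x-F_y|\le K)\le20\eps .
\]
\end{proposition}

\begin{proof}
We may assume $x\ne y$. By \eqref{gumbel}, at a cost of $\eps$ we may replace $\{|F_x-F_y|\le K\}$ by $\mathcal C=\{|\cE^1-\cE^2|\le K'\}$, with $K'=K'(K,\eps)$. Condition \eqref{hypA} follows from \eqref{greedy}. Apply Proposition~\ref{tube} twice, the second time with the paths interchanged. This gives
\[
 \sum_{t<T-r}\PP(\mathcal C,\ t\text{ is not linked})\le16\eps T .
\]
By \eqref{greedy} we can choose $B=B(r,\eps)$ so that $\sum_{t<T-r}\PP(t\text{ is not tame})\le\eps T$. Summing Lemma~\ref{meet} over $t$, we obtain
\[
 (T-r)\,\PP(\mathcal C,\ \tau>T)\le17\eps T+Cr ,
\]
which suffices for large $T$.
\end{proof}

\subsection{Counting near-optimal sites}

Sparsity will come from the next proposition, which is proved in Appendix~\ref{appB}. Let $X^\circ_\ell$ be the free energy of all paths that start and end at $0$, with weights collected at times $1,\dots,\ell$.

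\begin{proposition}[\textsf{Cheap upward deviations}]\label{cheap}
Let $\dl>0$.
\begin{enumerate}
\item[(i)] Under \eqref{SD} there is $\theta>0$ such that, for all large $\ell$ and all $\bn$ with $|\bn|=\ell$,
\[
 \PP\bigl(X(\bn)\ge e(\bn)+4\theta\ell\bigr)\ge e^{-\dl\theta\ell/2}.
\]
\item[(ii)] Under the hypotheses of Theorem~\ref{main_loc} there is $\theta>0$ such that, along some sequence $\ell\to\infty$,
\[
 \PP\bigl(X^\circ_\ell\ge p\ell+4\theta\ell\bigr)\ge e^{-\dl\theta\ell/2}
 \qquad\text{and}\qquad\EE(X^\circ_\ell-p\ell)_-=o(\ell).
\]
\end{enumerate}
\end{proposition}

For a finite family of real numbers $(V_c)$, put $\bar V=\bigoplus_cV_c$ and
\[
 N=\sum_c w_c,\qquad w_c=\min\{1,e^{\be(V_c-\bar V+3s)}\}.
\]
At $\be=\infty$ we read $w_c=\ind\{V_c\ge\bar V-3s\}$. Then $N\ge\#\{c:V_c\ge\bar V-3s\}$. For $\be<\infty$ we also have
\begin{equation}\label{dust}
 \sum_{c:\,V_c<\bar V-s}e^{\be(V_c-\bar V)}\le e^{-\be s}N .
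\end{equation}

\begin{lemma}[\textsf{Competition}]\label{compete}
Let $(Y_c)$ be random variables, each independent of all but $M$ members of the family, with $\PP(Y_c\ge4s)\ge e^{-\dl s/2}$. If $N>e^{\dl s}\ge4$, then
\[
 \PP\Bigl(\bigoplus_c(V_c+Y_c)<\bar V+s\Bigr)\le4Me^{-\dl s/2}.
\]
\end{lemma}

\begin{proof}
The sum $S=\sum_cw_c\ind\{Y_c\ge4s\}$ has mean at least $e^{\dl s/2}\ge2$ and variance at most $M\,\EE S$. Chebyshev's inequality gives $\PP(S<1)\le4M/\EE S$. If $S\ge1$, then $\bigoplus_c(V_c+Y_c)\ge\bar V+s$.
\end{proof}

\begin{proposition}\label{sparse}
Assume \eqref{SD}. Given $\dl,\eps,s_0>0$, there are $s\ge s_0$ and $T_2$ such that, for all $n\ge T\ge T_2$ and all $x,f$ with $F_x>-\infty$, a sample $\ga$ from $Q_x$ is $(\dl,s,\eps)$-sparse on $\{0,\dots,T-1\}$.
\end{proposition}

\begin{proof}
We may decrease $\dl$, so assume $\dl<\be/4$. Take $\theta$ from Proposition~\ref{cheap}(i), let $\ell$ be large, and put $s=\theta\ell$. Fix $k<T-\ell$.

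A \emph{cell} $c=(z,\bn)$ consists of a position at time $k$ and the step counts on $(k,k+\ell]$. We keep only cells used by a path of finite energy. Let $Y_c$ be the copy of $X(\bn)-e(\bn)$ based at $(k,z)$. Let $V_c$ be the sum of three terms: the free energy from $(0,x)$ to $(k,z)$, the number $e(\bn)$, and the free energy collected after leaving the endpoint of the cell. Then
\[
 F_x=\bigoplus_c(V_c+Y_c),
\]
and the families $(V_c)$ and $(Y_c)$ are independent. Set
\[
 \Delta^k(z)=\bar V-\max_{\bn}V_{(z,\bn)} .
\]
Replacing $\om$ by $\om-v$, $v\ge0$, lowers each of the two terms by an amount between $0$ and the right side of \eqref{deficit}. So $\Delta^k$ is a deficit function.

Let $c_k$ be the cell of $\ga$, and put $y_k=\EE(Y_{c_k})_+$. We claim that
\begin{equation}\label{typical}
 \frac1T\sum_{k<T-\ell}y_k\le C\sqrt\ell\log\ell .
\end{equation}
Consider the times $k$ in one residue class modulo $\ell$, say $q\le T/\ell$ of them. There are at most $(\ell+1)^{\nu(q+1)}$ possible sequences of cells. Along a fixed sequence the variables $Y_c$ are independent, and \eqref{conc} gives $\EE\exp(\ell^{-1/2}(Y_c)_+)\le2e^{\kappa/2}$. The expected maximum, over all sequences, of $\sum(Y_c)_+$ is therefore at most $Cq\sqrt\ell\log\ell$. Summing over the $\ell$ classes proves \eqref{typical}.

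By convexity of $\bigoplus$, the difference $F_x-\bar V$ is at most the $Q_x$-mean of $Y_{c_k}$. It is also at least an average of the $Y_c$ with weights that depend only on $(V_c)$. Hence
\[
 \EE(F_x-\bar V)_+\le y_k,\qquad\EE(F_x-\bar V)_-\le C\sqrt\ell .
\]
Apply Lemma~\ref{compete} conditionally on $(V_c)$, with $M=(4\varrho\ell+1)^d(\ell+1)^\nu$. It gives
\[
 \PP(N>e^{\dl s})\le y_k/s+4Me^{-\dl s/2}.
\]
Suppose now that $N\le e^{\dl s}$ and $F_x\ge\bar V-s/4$. Consider the cells with $V_c<\bar V-s$ and $Y_c\le s/4$. At $\be=\infty$ the geodesic uses none of them. At $\be<\infty$, by \eqref{dust}, their total $Q_x$-mass is at most $e^{-\be s/2}N\le e^{-\be s/4}$. Altogether,
\[
 \PP(\ga\text{ is crowded at time }k)\le\frac{5y_k+C\sqrt\ell}{s}+4Me^{-\dl s/2}+e^{-\be s/4}.
\]
By \eqref{typical}, the average of this bound tends to zero as $\ell\to\infty$, uniformly in $T$. The last $\ell$ times contribute at most $\ell/T$.
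\end{proof}

\subsection{Completion of the main theorem and immediate corollaries}\label{sec_done}

Given $K$ and $\eps$, take $\dl,s_0$ from Proposition~\ref{sparse_meet}, and then $s,T_2$ from Proposition~\ref{sparse}. For $T\ge\max\{T_1,T_2\}$, the probability in Theorem~\ref{main} is at most $20\eps$, uniformly in $n,f,x,y$. This proves the theorem. \hfill$\square$

\begin{proof}[Proof of Corollary~\ref{cor_semi}]
By countability, and by running the earlier path up to the starting time of the later one, it suffices to consider two points on the same level, say $(0,x)$ and $(0,y)$. Up to time $T$ the $\mathsf B$-paths are the polymers with terminal condition $f(w)=\bigoplus_z\mathsf B(T+1,w+z)$. Up to an additive constant, $f$ is independent of the weights at times $\le T$. Moreover, $F_x-F_y=\mathsf B(0,x)-\mathsf B(0,y)$ does not depend on $T$. Condition on the differences of $f$ and apply Theorem~\ref{main} to get
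\[
 \PP(\tau=\infty)\le\PP\bigl(|\mathsf B(0,x)-\mathsf B(0,y)|>K\bigr).
\]
Now let $K\to\infty$. When $\be<\infty$, the resulting coupling shows that bounded harmonic functions of the space-time chain are constant, which gives tail triviality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_p2p}]
Let $G(v,w)$ be the point-to-point free energy, and let $q$ be the coordinatewise maximum of $x$ and $y$. The difference $G(x,w)-G(q,w)$ is bounded below by the sum of the weights on a fixed path from $x$ to $q$, with $q$ omitted. For fixed $w$ its mean is $\bar G(w-x)-\bar G(w-q)$, where $\bar G(v)=\EE G(0,v)=O(N)$. A fixed translation changes only a fraction $O(1/N)$ of the box, so the average of this mean over $w$ is $O(1)$. Hence $\EE|G(x,w)-G(q,w)|$ is bounded in $N$. The same holds for $y$, so $G(x,w)-G(y,w)$ is tight. Apply Theorem~\ref{main} with $f=0$ at $w$ and $f=-\infty$ elsewhere.
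\end{proof}

\subsection{The free endpoint}\label{sec_free}

We now assume the hypotheses of Theorem~\ref{main_loc}. We allow the starting point to range over a finite set carrying arbitrary deterministic energies, and we write $F^{(n)}$ for the free energy. The representation of Section~\ref{sec_shift} still applies, with the initial energies included in $\zeta$.

Condition \eqref{hypA} holds here at every time. Indeed, given the weights at all other times, $\ga_t$ has a law of the form $q_ze^{\be\om_z}/\sum_yq_ye^{\be\om_y}$, where $\om_z=\om(t,z)$ and $q$ is a probability vector. The denominator is at least $\exp(\be\sum_yq_y\om_y)$. By independence and Jensen's inequality,
\[
 \EE|U'(\om(t,\ga_t))|\le\EE\bigl[|U'(\om_0)|e^{\be|\om_0|}\bigr]\,\EE e^{\be|\om_0|}.
\]
Similarly, $F^{(n+1)}-F^{(n)}-\be^{-1}\log\nu$ lies between an average of the new weights and an average of $\be^{-1}e^{\be\om_z}$. Thus these increments are bounded in $L^2$.

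\begin{proposition}[\textsf{Insertion of a slab}]\label{insert}
Given $\dl,s_0>0$ and $\eps\in(0,1/4)$, there are $s\ge s_0$ and $\ell$ such that, for all $n$ and all initial energies,
\[
 d_n=\EE F^{(n+\ell)}-\EE F^{(n)}-p\ell\ \ge\ -\eps^2s .
\]
If $d_n\le\eps s/4$, then a sampled path is $(\dl,s,\eps)$-sparse on every interval in $\{0,\dots,n\}$.
\end{proposition}

\begin{proof}
Assume $\dl<\be/2$. Take $\theta$ and a large $\ell$ from Proposition~\ref{cheap}(ii), and put $s=\theta\ell$. Fix $k\le n$. Let $V_z$ be the free energy of the paths through $(k,z)$, so that $\bar V=F^{(n)}$. Use the deficit function $\Delta^k(z)=\bar V-V_z$.

Insert $\ell$ independent layers of weights after time $k$. The new free energy $F^+$ has the law of $F^{(n+\ell)}$. Let $Y_z$ be the copy of $X_\ell^\circ-p\ell$ based at $z$ in the inserted layers. Keeping only the paths that enter and leave these layers at the same position, we get
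\[
 Z:=F^+-F^{(n)}-p\ell\ \ge\ \bigoplus_z(V_z+Y_z)-\bar V\ \ge\ \sum_ze^{\be(V_z-\bar V)}Y_z .
\]
So $\EE Z_-\le\EE(Y_0)_-\le\eps^2s$ for large $\ell$. Since $\EE Z=d_n$, the first claim follows.

If $d_n\le\eps s/4$, then $\PP(Z\ge s)\le\eps/2$. Lemma~\ref{compete} gives
\[
 \PP(N>e^{\dl s})\le\eps/2+4(4\varrho\ell+1)^de^{-\dl s/2}.
\]
On $\{N\le e^{\dl s}\}$, the quenched probability of $\Delta^k(\ga_k)>s$ is at most $e^{-\be s/2}$ by \eqref{dust}. The crowding probability is thus at most $\eps$ once $\ell$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_loc}]
Fix $\eps\in(0,1/4)$. Choose $K\ge1$ with $\PP(|\xi_1-\xi_2|>\be K)\le\eps$ in \eqref{gumbel}. Take $\dl,s_0$ from Proposition~\ref{tube}, then $s,\ell$ from Proposition~\ref{insert}, and finally $r$ and $T=T_0$ from Proposition~\ref{tube}. Put $R=2\varrho(r+T)$.

Suppose that $n\ge T-1$ and $d_n\le\eps s/4$, and consider two replicas with the same initial energies. Every $k\le n$ lies in an interval of $T$ times. By Proposition~\ref{tube}, this interval contains a time $t$ with $\PP(\ga^2_t\notin D_t^r(\ga^1))\le9\eps$. Since the steps are bounded,
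\begin{equation}\label{close}
 \PP(\|\ga^1_k-\ga^2_k\|>R)\le9\eps\qquad\text{for all }k\le n .
\end{equation}

For the polymer from the origin, $\EE F^{(n)}=pn+o(n)$, so $d_n$ has Ces\`aro mean zero. As $d_n\ge-\eps^2s$, the set $\{n:d_n>\eps s/4\}$ has upper density at most $4\eps$. This proves (ii).

For (i), let $\cF_j$ be generated by the weights at times $\le j$. Put
\[
 \phi_n=Q_0^{(n)}\otimes Q_0^{(n)}\{\|\ga^1_n-\ga^2_n\|>R\},
 \qquad
 \widetilde d_n=\EE\bigl[F^{(n+\ell)}-F^{(n)}\mid\cF_{n-T}\bigr]-p\ell .
\]
Given $\cF_{n-T}$, the last $T$ times form a polymer with deterministic initial energies. Hence $\widetilde d_n\ge-\eps^2s$, and \eqref{close} gives $\EE[\phi_n\mid\cF_{n-T}]\le9\eps$ whenever $\widetilde d_n\le\eps s/4$. Subtract from $\phi_n$ and from $F^{(n+\ell)}-F^{(n)}$ their conditional means. Along each residue class modulo $T+\ell$, the results are martingale differences bounded in $L^2$, so their Ces\`aro means vanish almost surely. Also $F^{(n)}/n\to p$ almost surely, by \eqref{weights}. Therefore $\widetilde d_n$ has Ces\`aro mean zero, and $\limsup_N N^{-1}\sum_{n\le N}\phi_n\le13\eps$ almost surely. Finally, $\max_zQ_0^{(n)}\{\|\ga_n-z\|\le R\}\ge1-\phi_n$.

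For (iii), the points $(0,x)$ and $(0,y)$ have a common descendant $(j,q)$. The free energy from $(0,x)$ minus that from $(j,q)$ is bounded below by a sum of $j$ weights. Its mean is $\EE F^{(n)}-\EE F^{(n-j)}$, which is bounded. The same holds for $y$, so $F_x-F_y$ is tight in $n$. Choose $K$ with $\PP(|F_x-F_y|>K)\le\eps$ for all $n$. Take $\dl,s_0$ from Proposition~\ref{sparse_meet} and $s,\ell$ from Proposition~\ref{insert}. For large $T$ we obtain $\rmP^{(n)}_{x,y}(\tau>T)\le21\eps$ for all $n\ge T$ outside a set of upper density $4\eps$.
\end{proof}

\appendix

\section{Fractional moments}\label{appA}

A \emph{step cost} is a vector $a\in[-\infty,\infty)^{\cR}$ with at least one finite entry. We use the convention $(-\infty)\cdot0=0$. For $0<m<\infty$ put $X^a(\bn)=X(\bn)+a\cdot\bn$ and $\varphi_m(\bn)=m^{-1}\log\EE e^{mX(\bn)}$, and define
\[
 p(a)=\sup_{\bn\ne0}\frac{e(\bn)+a\cdot\bn}{|\bn|},\qquad
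 p_m(a)=\sup_{\bn\ne0}\frac{\varphi_m(\bn)+a\cdot\bn}{|\bn|},\qquad
 M_\ell(m)=\sum_{|\bn|=\ell}\EE e^{mX^a(\bn)} .
\]
Concatenation of paths makes $e$ and $\varphi_m$ superadditive. By \eqref{conc},
\begin{equation}\label{pm}
 p(a)\le p_m(a)\le p(a)+\kappa m/2 .
\end{equation}

Let $m\le\be$. The inequality $e^{m\bigoplus u_i}\le\sum e^{mu_i}$ makes $M_\ell(m)$ submultiplicative in $\ell$. The sum defining it has at most $(\ell+1)^\nu$ terms. Hence $\ell^{-1}\log M_\ell(m)$ converges to its infimum, and superadditivity identifies the limit as $mp_m(a)$. Thus
\begin{equation}\label{sandwich}
 e^{m\ell p_m(a)}\le M_\ell(m)\le(\ell+1)^\nu e^{m\ell p_m(a)},\qquad m\le\be .
\end{equation}
It follows that, uniformly in $a$,
\begin{equation}\label{blocks}
 \begin{aligned}
 \max_{|\bk|=\ell}\bigl(\varphi_m(\bk)+a\cdot\bk\bigr)&\ge\ell p_m(a)-\nu m^{-1}\log(\ell+1),\\
 \max_{|\bk|=\ell}\bigl(e(\bk)+a\cdot\bk\bigr)&\ge\ell p(a)-C\sqrt\ell\log(\ell+1).
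 \end{aligned}
\end{equation}
The second line comes from the first with $m=\min\{\be,\ell^{-1/2}\}$ and from \eqref{conc}. These bounds show that $p(0)=p$. For $\be<\infty$ we have $M_\ell(\be)=M_1(\be)^\ell$, so
\begin{equation}\label{annealed}
 \be p_\be(a)=\lambda(\be)+\log\sum_ze^{\be a_z}.
\end{equation}

\begin{proposition}\label{strict}
If $p_{m_0}(a)>p(a)$ for some finite $m_0\le\be$, then $p_m(a)>p(a)$ for every $m>0$.
\end{proposition}

\begin{proof}
Add a constant to $a$ so that $p(a)=0$, and suppose that the conclusion fails. The function $m\mapsto p_m(a)$ is nondecreasing and lower semicontinuous. So there is $m_*\in(0,m_0)$ such that $p_m(a)=0$ exactly for $m\le m_*$. In particular,
\begin{equation}\label{upper}
 \EE e^{m_*X^a(\bn)}\le1\qquad\text{for all }\bn .
\end{equation}
Write $G_n=\bigoplus_{|\bn|=n}X^a(\bn)$. We will contradict the bound $\EE e^{m_*G_N}\le M_N(m_*)\le(N+1)^\nu$.

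\smallskip\noindent
\emph{Step 1: a polynomial lower bound.}
Since $M_n(m_*/2)\ge1$, some $\bn$ with $|\bn|=n$ satisfies $\EE e^{m_*X^a(\bn)/2}\ge(n+1)^{-\nu}$. By \eqref{upper} and the Paley--Zygmund inequality, $e^{m_*X^a(\bn)/2}$ is at least $(n+1)^{-\nu}/2$ with probability at least $(n+1)^{-2\nu}/4$. Hence
\begin{equation}\label{base}
 \EE\min\{1,e^{m_*G_n}\}\ge(n+1)^{-4\nu}/16 .
\end{equation}

\smallskip\noindent
\emph{Step 2: rare segments.}
For each $\eta>0$ and all large $s$, there is $\bq$ with $|\bq|\le C_\eta s$ and
\begin{equation}\label{rare}
 e^{-(m_*+\eta)s}\le\PP(X^a(\bq)\ge s)\le e^{-m_*s}.
\end{equation}
The upper bound holds for every $\bq$, by \eqref{upper}. For the lower bound, choose $\bk$ so that $\psi(m)=\log\EE e^{mX^a(\bk)}$ is positive at $m_*+\eta/2$. The convex function $\psi$ has $\psi(0)=0$ and $\psi(m_*)\le0$. So it has a zero $m_1\in[m_*,m_*+\eta/2)$ with $\psi'(m_1)>0$. Let $j=\lceil s/\psi'(m_1)+s^{2/3}\rceil$. Under the exponential tilt with parameter $m_1$, a sum of $j$ independent copies of $X^a(\bk)$ lies in $[s,s+Cs^{2/3}]$ with probability tending to one. Undoing the tilt proves \eqref{rare} with $\bq=j\bk$.

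\smallskip\noindent
\emph{Step 3: planting the segments.}
Let $k=12\nu$, $s=K\log n$, and $\eta=1/(2K)$, where the constant $K$ is chosen below. Take $\bq$ from Step 2, and put
\[
 \ell=|\bq|=O(\log n),\qquad N=n+k\ell,\qquad q=\PP(X^a(\bq)\ge s).
\]
Then $qe^{m_*s}\ge n^{-1/2}$. Call a site $(t,z)$ \emph{marked} if the copy of $X^a(\bq)$ based there is at least $s$. This depends only on the weights in its \emph{box}, $(t,t+\ell]\times\{z':\|z'-z\|\le\varrho\ell\}$. Let $\mathcal N$ be the number of marked sites in
\[
 \mathcal Q=\{(t,z):0\le t\le N,\ \|z\|\le\varrho N\}.
\]

Take times $0<t_1<\dots<t_k<n$ and positions $z_1,\dots,z_k$ of norm at most $\varrho N$. Consider the sites $v_i=(t_i+(i-1)\ell,z_i)$. Let $A$ be the event that all of them are marked, so that $\PP(A)=q^k$. Let $W$ be the sum of the following $k+1$ free energies, with step cost $a$:
\begin{itemize}
\item from the origin to $v_1$;
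\item for $i<k$, from the endpoint of the $\bq$-segment based at $v_i$ to $v_{i+1}$;
\item from the endpoint of the last segment to level $N$, with free endpoint.
\end{itemize}
In each of them the weight at the initial point is omitted. On $A$ we have $G_N\ge W+ks$. The event $A$ occurs for at most $\mathcal N^k$ choices of $(t,z)$. Therefore, for any $D\ge1$,
\begin{equation}\label{count}
 e^{m_*G_N}\ge e^{km_*s}D^{-k}\sum_{t,z}\min\{1,e^{m_*W}\}\,\ind_A\,\ind\{\mathcal N\le D\}.
\end{equation}

Let $D=k(2\ell+1)(4\varrho\ell+1)^d$. This bounds the number of sites whose box meets the box of some $v_i$. Let $E$ be the event that a site of $\mathcal Q$ whose box meets none of these $k$ boxes is marked. Then $\mathcal N\le D$ off $E$, and $\PP(E)\le|\mathcal Q|e^{-m_*s}$. The pair $(W,E)$ is independent of $A$.

Fix the times. Delete the $k$ slabs, and shift each later part of the environment back by the displacement of the deleted segments. The result is again i.i.d., so $\bigoplus_zW$ has the law of $G_n$. Since $m_*\le\be$,
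\[
 \sum_z\EE\min\{1,e^{m_*W}\}\ge\EE\min\{1,e^{m_*G_n}\}.
\]
Taking expectations in \eqref{count} and using \eqref{base}, we find
\[
 (N+1)^\nu\ge\binom{n-1}{k}\Bigl(\frac{qe^{m_*s}}D\Bigr)^k
 \Bigl(\frac{(n+1)^{-4\nu}}{16}-|\mathcal Q|^{k+1}n^{-m_*K}\Bigr).
\]
Choose $K$ with $m_*K>(d+1)(k+1)+4\nu$. The right side is then at least $n^{k/2-4\nu-o(1)}=n^{2\nu-o(1)}$. This is a contradiction for large $n$.
\end{proof}

\section{Cheap upward deviations}\label{appB}

\begin{lemma}[\textsf{Uniformity in the step cost}]\label{uniform}
Assume \eqref{SD}. For every finite $m\in(0,\be]$, we have $\inf_a\bigl(p_m(a)-p(a)\bigr)>0$.
\end{lemma}

\begin{proof}
Adding a constant to $a$ does not change the difference. So we may restrict to the compact set of $a\in[-\infty,0]^{\cR}$ with $\max_za_z=0$. On this set $p_m$ is a supremum of continuous functions. By \eqref{sandwich} it is also an infimum of continuous functions, so it is continuous. By \eqref{pm}, $p(\cdot)$ is continuous as well. It remains to check the hypothesis of Proposition~\ref{strict} for each $a$.

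If $\be=\infty$, then $p_m(a)\ge\lambda(m)/m\to\infty$ as $m\to\infty$, because the weights are unbounded. If $\be<\infty$, put
\[
 h(m)=m^{-1}\Bigl(\lambda(m)+\log\sum_ze^{ma_z}\Bigr).
\]
Then $p(a)\le h(m)$ for $m\le\be$ by \eqref{sandwich}, and $h(\be)=p_\be(a)$ by \eqref{annealed}. The number $\be^2h'(\be)$ equals $\be\lambda'(\be)-\lambda(\be)$ minus the entropy of a probability vector on $\cR$. It is positive by \eqref{SD}. Hence $p(a)<p_\be(a)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cheap}]
(i) Let $m=\min\{\dl/32,\be\}$, and let $b>0$ be the infimum in Lemma~\ref{uniform}. By \eqref{blocks}, we can fix $\ell_0$ such that, for every $a$,
\begin{equation}\label{good}
 \begin{aligned}
 \max_{|\bk|=\ell_0}\bigl(\varphi_m(\bk)+a\cdot\bk\bigr)&\ge\ell_0\bigl(p(a)+b/2\bigr),\\
 \max_{|\bk|=\ell_0}\bigl(e(\bk)+a\cdot\bk\bigr)&\ge\ell_0\bigl(p(a)-b/8\bigr).
 \end{aligned}
\end{equation}
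Let $|\bn|=\ell$, $\bar e=e(\bn)/\ell$, and $v=\ell_0\bn/\ell$. For a function $g$ on the finite set of blocks $\{|\bk|=\ell_0\}$, linear programming duality gives
\[
 \max\Bigl\{\sum_\bk x_\bk g(\bk):x\ge0,\ \sum_\bk x_\bk=1,\ \sum_\bk x_\bk\bk=v\Bigr\}
 =\inf_{a\in\R^{\cR}}\max_\bk\bigl(g(\bk)+a\cdot(\bk-v)\bigr).
\]
By definition, $\ell_0p(a)-a\cdot v\ge\ell_0\bar e$. So \eqref{good} provides probability vectors $x,y$ on the blocks, both with mean $v$, such that
\begin{equation}\label{mix}
 \sum_\bk x_\bk\varphi_m(\bk)\ge\ell_0(\bar e+b/2),\qquad
 \sum_\bk y_\bk e(\bk)\ge\ell_0(\bar e-b/8).
\end{equation}

Tilt the law of $X(\bk)$ by the density $e^{m(X(\bk)-\varphi_m(\bk))}$, and let $\mu_\bk$ be the tilted mean. The relative entropy is $m(\mu_\bk-\varphi_m(\bk))\ge0$. Put
\[
 G=\ell_0^{-1}\sum_\bk x_\bk\mu_\bk-\bar e\ \ge\ b/2,\qquad\rho=b/(2G)\le1 .
\]
Concatenate, for each $\bk$, $\lfloor\rho x_\bk\ell/\ell_0\rfloor$ blocks that will be tilted and $\lfloor(1-\rho)y_\bk\ell/\ell_0\rfloor$ blocks that will not. Complete the step counts to $\bn$ by a fixed path of bounded length. Then $X(\bn)$ is at least the sum $S$ of the independent free energies of these pieces.

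Under the product of the tilts, \eqref{mix} shows that $S$ has mean at least $\ell(\bar e+3b/8)-O(1)$. The logarithm of the density has mean at most $\rho mG\ell=mb\ell/2$. Both variances are $O(\ell)$. These bounds are uniform in $\bn$, since there are finitely many types of blocks. For large $\ell$, Chebyshev's inequality shows that, with tilted probability at least $1/2$,
\[
 S\ge\ell(\bar e+b/4)\qquad\text{and the density is at most }e^{3mb\ell/4}.
\]
Hence $\PP(X(\bn)\ge e(\bn)+b\ell/4)\ge e^{-mb\ell}$. Take $\theta=b/16$, so that $mb\le\dl\theta/2$.

(ii) Keep the same $m$. By \eqref{annealed}, very strong disorder says that $p_\be(0)>p$. Proposition~\ref{strict} gives $b=p_m(0)-p>0$. By \eqref{blocks}, for a large $\ell_0$ there are blocks $\bk,\bk'$ of length $\ell_0$ with
\[
 \varphi_m(\bk)\ge\ell_0(p+b/2),\qquad e(\bk')\ge\ell_0(p-b/8).
\]
The reflection of a block through the origin has the same law and the opposite displacement. For $\ell\in2\ell_0\mathbb N$, repeat the construction in (i) with $\bar e=p$. Use $\bk$ for the tilted blocks and $\bk'$ for the others, and follow every block by its reflection. The total displacement is zero, so $X^\circ_\ell\ge S$, and the first bound follows.

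Finally, by \eqref{blocks} there is $\bk''$ with $|\bk''|=\ell/2$ and $e(\bk'')\ge p\ell/2-o(\ell)$. Concatenate it with its reflection and use \eqref{conc}. This gives $\EE(X^\circ_\ell-p\ell)_-=o(\ell)$.
\end{proof}

\end{document}
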